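\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\renewcommand\P{{\mathbb P}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Gm{{\mathbb G}_m}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cU{\mathcal U}
\newcommand\cX{\mathcal X}
\newcommand\Preper{\mathrm{Preper}}
\newcommand\eps{\varepsilon}
\newcommand\hh{\hat h}

\begin{document}

\title{Common points of polynomial orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be complex polynomials of degree $d\geq 2$ with no common iterate. We show that an orbit of $f$ and an orbit of $g$ share at most $B$ points, where $B$ depends only on $d$. More generally, we prove a uniform dynamical Mordell--Lang theorem for the map $(f,g)$ and plane curves through $(\infty,\infty)$, with a bound depending only on degrees. Points of small height are handled by the recent uniform dynamical Bogomolov theorem. For points of large height we combine a gap principle, a bound on the degree of the field of definition, and a Thue--Siegel--Roth argument in which the number of approximations does not depend on that field.
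\end{abstract}

\maketitle

\section{Introduction}

For a polynomial $f\in\C[z]$ of degree $d\geq2$ and a point $a\in\C$, write
$$\cO_f(a)=\{a,f(a),f^2(a),\ldots\}$$
for the orbit of $a$. Infinitely many points of an orbit determine the polynomial up to iteration. Precisely, Ghioca, Tucker and Zieve \cite{GTZ1} proved that
\begin{equation}\label{gtz}
|\cO_f(a)\cap\cO_g(b)|=\infty \quad\Longrightarrow\quad f^n=g^n \mbox{ for some } n\geq1
\end{equation}
whenever $f$ and $g$ both have degree $d$. Their proof rests on Siegel's theorem on integral points. It gives no bound on a finite intersection that is independent of the polynomials and the orbits. We show that a bounded number of common points already forces the conclusion of \eqref{gtz}.

\begin{theorem}\label{orbits}
For each $d\geq2$ there is a constant $B=B(d)$ such that
$$|\cO_f(a)\cap\cO_g(b)|\leq B$$
for all $a,b\in\C$ and all $f,g\in\C[z]$ of degree $d$ with no common iterate.
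\end{theorem}

\begin{remark}
The constant must grow with $d$; see \S\ref{growth}. By passing to iterates, the theorem extends to polynomials whose degrees are powers of a common integer. Taking $g$ to be the complex conjugate of $f$, we see that if an orbit of $f$ has more than $B(d)$ real points, then some iterate of $f$ has real coefficients.
\end{remark}

Theorem \ref{orbits} concerns the diagonal in $\A^2$ and the map
$$\Phi(x,y)=(f(x),g(y)).$$
Call an irreducible curve $Z\subset\A^2$ \emph{admissible} if its closure in $\P^1\times\P^1$ contains $(\infty,\infty)$. Examples are the lines not parallel to an axis, the components of curves $p(x)=q(y)$ with $p,q$ nonconstant polynomials, and a general plane curve of any given degree.

\begin{theorem}\label{curves}
For each $d\geq2$ and $\delta\geq1$ there is a constant $B=B(d,\delta)$ with the following property. Let $f,g\in\C[z]$ have degree $d$, and let $Z$ be an admissible curve of degree at most $\delta$ that is not periodic for $\Phi$. Then every orbit of $\Phi$ meets $Z$ in at most $B$ points.
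\end{theorem}

\subsection{Motivation and background}
Mazur \cite{Mazur} asked whether the number of points of a curve in a finite rank subgroup of its Jacobian is bounded in terms of the genus and the rank. The answer is yes, by Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuhne}. DeMarco, Krieger and Ye \cite{DKY} formulated a dynamical counterpart of the case of rank zero, a uniform bound on $|\Preper(f)\cap\Preper(g)|$, and proved it for the family $z^2+c$. Their conjecture has now been proved by Gong--Yap \cite{GY} for polynomials, and by Ji--Yap \cite{JY} and DeMarco--Mavraki \cite{DM} for rational maps.

In positive rank, the role of a finitely generated group is played by a finite union of orbits. Our results give the corresponding statement for polynomials. The case $r=0$ below is the theorem of Gong and Yap.

\begin{corollary}\label{rank}
Let $f,g\in\C[z]$ have degree $d\geq 2$, with $\Preper(f)\neq\Preper(g)$. Let $\Gamma_f$ be the union of $\Preper(f)$ and $r$ orbits of $f$, and let $\Gamma_g$ be the union of $\Preper(g)$ and $r$ orbits of $g$. Then $|\Gamma_f\cap\Gamma_g|\leq B\,(r+1)^2$, where $B$ depends only on $d$.
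\end{corollary}

Without uniformity, Theorem \ref{curves} is a case of the dynamical Mordell--Lang conjecture \cite{BGT}. It is due to Ghioca--Tucker--Zieve for lines \cite{GTZ1,GTZ2} and to Xie for all curves over $\Qbar$ \cite{Xie}; see \cite{Zhang} for a recent preprint on arbitrary split maps. Bell, Ghioca and Satriano \cite{BGS} conjectured that the number of returns of one fixed orbit to the fibers of a morphism is bounded, provided each number is finite, and they proved this for \'etale maps. Theorem \ref{curves} confirms their conjecture for $\Phi$ and the morphisms $p(x)-q(y)$, with a bound that is also independent of the orbit and of the coefficients of $\Phi$.

\subsection{Further results and proof strategy}
Fix $d$ and $\delta$. Throughout, $C$ denotes a positive constant depending only on $d$ and $\delta$, which may change from line to line.

Conjugating $f$ and $g$ separately, we may assume that both are monic and centered. A \emph{triple} $(f,g,Z)$ consists of two such polynomials of degree $d$ and an admissible curve $Z=\{F=0\}$ of degree at most $\delta$, with $F$ irreducible. Certain \emph{special} triples, which include those with $Z$ preperiodic, are treated directly in Section \ref{examples}. For a triple over $\Qbar$ we put
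$$H=1+h(f)+h(g)+h(F),\qquad \hh(x,y)=\hh_f(x)+\hh_g(y),$$
where $h$ is the Weil height and $\hh_f,\hh_g$ are the canonical heights. An integer $n\geq0$ is a \emph{return time} of a point $P$ if $\Phi^n(P)\in Z$. We call $P$ \emph{large} if $\hh(P)\geq AH$, where $A$ is a constant depending only on $d$ and $\delta$ that is fixed in \S\ref{large}.

By the uniform dynamical Bogomolov theorem, all but boundedly many of the points of an orbit on $Z$ are large. The work of this article is to count the large ones. In the next three theorems, $(f,g,Z)$ is a non-special triple over $\Qbar$ and $P\in Z(\Qbar)$.

\begin{theorem}\label{gap}
If $0=n_0<n_1<\cdots<n_{2\delta}$ are return times of $P$, then
$$\hh(P)\leq C\,(H+n_{2\delta}).$$
\end{theorem}

Heights grow exponentially along an orbit, so this forces the return times of a large point to grow like a tower of exponentials. The same inequality, applied at all points of a parameter space, controls the field of definition.

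\begin{theorem}\label{degree}
There is an integer $J=J(d,\delta)\geq 2\delta$ such that, if $P$ is large and $0=n_0<\cdots<n_J$ are return times, then $f$, $g$, $Z$ and $P$ are defined over a number field of degree at most $\exp(Cn_J)$.
\end{theorem}

Finally, only boundedly many returns can be late and far apart when compared with that degree.

\begin{theorem}\label{late}
There is an integer $m=m(d,\delta)$ with the following property. Suppose that $P$ is large and that $f,g,Z,P$ are defined over a number field of degree $D$. Put $E=\exp\big((D+\hh(P))^C\big)$. Then $P$ has no return times $t_1,\ldots,t_m$ with $t_1\geq E$ and $t_{j+1}-t_j\geq E$ for all $j<m$.
\end{theorem}

A tower of exponentials passes $E$ after a bounded number of steps. The three theorems therefore give Theorem \ref{curves} over $\Qbar$, and the statement over $\C$ follows by specialization.

\subsection{Comparison with earlier work}
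The division into small and large points follows \cite{DGH}, where large points are counted with the inequalities of Mumford and Vojta. That count grows with the rank of a Mordell--Weil group, which we cannot control here. Similarly, the usual quantitative forms of the theorems of Roth and Siegel depend on the number of places involved.

We avoid this dependence by working at a single place, and compensate by pulling $Z$ back under a high iterate of $\Phi$. The resulting curves have many branches at $(\infty,\infty)$. These branches are defined over radical extensions, so a tuple of branches has few Galois conjugates. Consequently a bounded number of approximations suffices for the method of Thue, Siegel and Roth. The construction in Section \ref{roth} is otherwise classical; its use of branches at infinity goes back to Runge and appears in the proof of Siegel's theorem by Corvaja and Zannier \cite{CZ}. Comparing B\"ottcher coordinates along a branch is also a familiar device; see for example \cite{DGKNTY,Nguyen}.

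\subsection{Scope and effectiveness}
We give no numerical value for $B$. We rely on the recent preprints \cite{JY,MY} for points of small height and on \cite{DM} for preperiodic curves; the statements used are recalled below. As in Roth's theorem, we bound the number of returns but not their size. The method does not reach rational maps, or curves that miss $(\infty,\infty)$, or Theorem \ref{orbits} for multiplicatively independent degrees.

\subsection{Outline}
Section \ref{examples} contains an example and treats special triples. Section \ref{local} gives the local estimates, and Section \ref{small} recalls the bound for small points. Theorems \ref{gap} and \ref{degree} are proved in Section \ref{gapsection}, and Theorem \ref{late} in Sections \ref{roth} and \ref{latesection}. We prove Theorem \ref{curves} in Section \ref{curveproof}, and Theorem \ref{orbits} and Corollary \ref{rank} in Section \ref{orbitproof}.

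\section{Basic examples}\label{examples}

\subsection{Dependence on the degree}\label{growth}
Let $f$ be monic of degree $d$, let $a$ have infinite orbit, and put
$$g(z)=f(z)+\prod_{i=0}^{d-1}\big(z-f^i(a)\big).$$
Both $\cO_f(a)$ and $\cO_g(a)$ contain $a,f(a),\ldots,f^d(a)$. The leading coefficient of $g$ is $2$, so there is no common iterate. Thus $B(d)\geq d+1$.

\subsection{Special triples}
A polynomial is \emph{exceptional} if it is conjugate to $z^d$ or, up to sign, to a Chebyshev polynomial. There are finitely many monic centered ones. Each satisfies $f(\pi_f(u))=\pi_f(u^d)$, where $\pi_f(u)=u+\zeta/u$ and $\zeta^d=\zeta$.

We call a triple \emph{special} if $Z$ is preperiodic for $\Phi$, or if $f$ and $g$ are both exceptional and $Z$ is the closure of the image under $\pi=(\pi_f,\pi_g)$ of a coset of a one-dimensional subtorus of $\Gm^2$.

\begin{lemma}\label{special}
The special triples form a constructible set, defined over $\Q$, in the space of coefficients of $(f,g,F)$. If a triple over $\C$ is special and $Z$ is not periodic, then every orbit meets $Z$ in at most $C$ points.
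\end{lemma}

\begin{proof}
If exactly one of $f,g$ is exceptional, then no admissible curve is preperiodic \cite{GNY}.

Suppose that neither is exceptional and $Z$ is preperiodic. By \cite[Theorem 1.2]{DM}, we have $(f^i,g^j)^n(Z)=(f^i,g^j)^{n'}(Z)$ for some $1\leq i,j\leq C$ and $0\leq n<n'\leq C$. Comparing degrees on the periodic curve gives $i=j$. So the condition is constructible, and the forward images of $Z$ are at most $C$ curves of degree at most $C$. If $P$ and $\Phi^n(P)$ lie on $Z$, with $n\geq1$, then $\Phi^n(P)\in Z\cap\Phi^n(Z)$. When $Z$ is not periodic, B\'ezout's theorem leaves at most $C$ possibilities for this point.

Suppose that both are exceptional. If $Z$ is preperiodic, then $\pi^{-1}(Z)$ has infinitely many torsion points, so it contains a coset by the theorem of Ihara, Serre and Tate. The special curves are therefore exactly the images of cosets. The bound on the degree allows finitely many subtori, so they form a constructible set.

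For such a curve, $\pi^{-1}(Z)$ is a union of at most four cosets $\{\chi=c\}$, with $\chi$ a primitive character. At most $2\delta$ points of $Z$ lie on the axes. Lift the first point of the orbit on $Z$ that is not on the axes to $Q\in\Gm^2$. The later points of the orbit lift to the powers $Q^{d^n}$. If $Q^{d^n}$ and $Q^{d^{n'}}$ lie on the same coset, with $n<n'$, then $c^{d^{n'-n}}=c$, and so $Z$ is periodic. Otherwise the orbit meets $Z$ in at most $2\delta+4$ points.
\end{proof}

\section{Local estimates}\label{local}

Let $K$ be a number field. The absolute values $|\cdot|_v$ extend the usual ones on $\Q$, and $r_v=[K_v:\Q_v]/[K:\Q]$. Inequalities involving algebraic numbers outside $K$ are meant for every extension of $v$. For a polynomial $F$, let $\|F\|_v$ be the largest absolute value of a coefficient, and let $h(F)=\sum_v r_v\log\|F\|_v$. An \emph{adelic radius} is a collection $\rho=(\rho_v)$ of real numbers $\rho_v\geq1$, almost all equal to $1$. Its height is $h(\rho)=\sum_v r_v\log\rho_v$.

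For a triple over $K$, let $G_{f,v}=\lim d^{-n}\log^+|f^n|_v$ be the escape rate, so that $\hh_f=\sum_v r_vG_{f,v}$. The difference $|G_{f,v}-\log^+|\cdot|_v|$ is bounded by $\log\rho_v$ for an adelic radius of height at most $CH$. In particular $|\hh_f-h|\leq CH$, and the same holds for $g$. Since $Z$ is neither vertical nor horizontal, we also have
\begin{equation}\label{xy}
h(y)\leq C\,(h(x)+H)\quad\mbox{for } (x,y)\in Z(\Qbar).
\end{equation}

\subsection{Branches at infinity}
Let $F\in K[X,Y]$ be irreducible, of positive degree in $Y$ and of total degree at most $k$, where $k\geq2$. By the \emph{roots} of $F$ we mean its roots in $Y$, expanded as Puiseux series
$$Y(X)=\sum_{\lambda\geq-k}y_\lambda X^{-\lambda}.$$
In each root, the exponents $\lambda$ have a common denominator at most $k$. A root is \emph{unbounded} if it involves a positive power of $X$. We use the following form of Eisenstein's theorem \cite{BB}.

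\begin{lemma}\label{eisenstein}
There is an adelic radius $\rho$ with $h(\rho)\leq k^c(1+h(F))$, where $c$ is an absolute constant, such that $|y_\lambda|_v\leq\rho_v^{\lambda+k+1}$ for every root of $F$ and all $\lambda$ and $v$.
\end{lemma}

We may assume that $\rho_v$ also bounds the zeros of the leading coefficient of $F$ in $Y$. If $F(x,y)=0$ and $|x|_v>\rho_v$, then $y=Y(x)$ for some root $Y$ and some determination of the fractional powers of $x$. We then say that $(x,y)$ \emph{lies on $Y$ at $v$}.

\subsection{B\"ottcher coordinates}
Let $\phi_f(z)=z+O(1/z)$ be the B\"ottcher series of $f$, which satisfies $\phi_f(f(z))=\phi_f(z)^d$. It is given by
$$\phi_f(z)=z\prod_{j\geq0}\left(\frac{f^{j+1}(z)}{f^j(z)^d}\right)^{1/d^{j+1}}.$$
Put $C_v=C$ if $v$ is archimedean or divides $d$, and $C_v=1$ otherwise. For $|z|_v>C_v\|f\|_v$ the quotients tend to $1$ doubly exponentially in $j$, which compensates for the denominators $d^{j+1}$. So $\phi_f(z)/z$ is analytic in this region and lies within distance less than $1$ of $1$, and within $1/2$ if $v$ is archimedean. See also \cite[\S6]{DGKNTY}.

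Put $e=\delta!$. For a triple, the roots of $F$ are Laurent series in $X^{-1/e}$. Let $Y=\alpha X^{p/q}+\cdots$ be an unbounded root, where $\alpha\neq0$ and $p,q$ are coprime positive integers. Define a series $\eps_Y$ by
\begin{equation}\label{deviation}
\phi_g(Y)^q=\alpha^q\,\phi_f(X)^p\,(1+\eps_Y).
\end{equation}
If $\eps_Y\neq0$, its leading term has the form $c_YX^{-\kappa}$ with $\kappa\geq1/e$.

\begin{lemma}\label{bottcher}
For each triple over $K$ there is an adelic radius $\rho$ with $h(\rho)\leq CH$ such that the following hold whenever $(x,y)\in Z$ and $\min\{|x|_v,|y|_v\}>\rho_v$.
\begin{enumerate}
\item We have $|f(x)|_v\geq|x|_v^{3/2}$ and $|g(y)|_v\geq|y|_v$. The series $\phi_f$ and $\phi_g$ converge at $x$ and $y$, and their functional equations hold there.
\item The point $(x,y)$ lies on an unbounded root $Y$ at $v$, and \eqref{deviation} holds at this point.
\item If $\eps_Y\neq0$, then $|x|_v^{-1.1\kappa}\leq|\eps_Y(x)|_v\leq|x|_v^{-0.9\kappa}$.
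\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\kappa\leq C$. Consider an irreducible algebraic family of triples. By Eisenstein's theorem over its function field, the roots of the generic $F$ specialize to the roots of $F$ on a dense open subset of a finite cover of the base. After shrinking this subset, the generically nonzero coefficients $\alpha$ and $c_Y$ do not vanish on it. So $\kappa$ is constant there for each root. Noetherian induction on the space of triples gives the bound.

Now start with the radius of Lemma \ref{eisenstein}, and make it at least $C_v\|f\|_v\|g\|_v$. We will enlarge it a bounded number of times, in three ways: we raise it to a bounded power, we multiply it by a constant at the archimedean places, or we make it exceed $|\gamma|_v^{\pm1}$ for a nonzero number $\gamma$ of bounded degree over $K$ and height at most $CH$. Each operation preserves the bound $h(\rho)\leq CH$.

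Statement (1) is clear. A root that is not unbounded has values of size at most $\rho_v^C$ for $|x|_v>\rho_v^C$, so after enlarging $\rho$ the point must lie on an unbounded root. Lemma \ref{eisenstein} gives $h(\alpha)\leq CH$. After another enlargement, the leading term of each unbounded root dominates for $|X|_v>\rho_v$, and its value lies in the domain of $\phi_g$. This gives (2).

On that region $\eps_Y$ is an analytic function of $X^{-1/e}$, bounded by $1$ at the finite places and by $C$ at the others. By Cauchy's inequalities, its coefficient of $X^{-\lambda}$ is at most $\rho_v^{C\lambda}$. Since $\kappa\leq C$, it follows that $h(c_Y)\leq CH$. Make $\rho_v$ exceed $|c_Y|_v^{\pm1}$ and raise it to a large bounded power. The leading term of $\eps_Y$ then dominates, and (3) follows.
\end{proof}

\subsection{Places where both coordinates escape}
For $P=(x,y)$, put
$$G_v(P)=\min\{G_{f,v}(x),G_{g,v}(y)\}.$$
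The next lemma is where admissibility is used.

\begin{lemma}\label{mass}
For each triple over $\Qbar$ and each $P\in Z(\Qbar)$, we have
$$\hh(P)\leq C\Big(H+\sum_v r_vG_v(P)\Big).$$
\end{lemma}

\begin{proof}
Consider an irreducible family of admissible curves, and let $k$ be an algebraic closure of the function field of its base. By Riemann--Roch, the normalization of the generic curve carries a nonconstant function $z$ all of whose poles lie above $(\infty,\infty)$. Then $z$ is integral over $k[X]$ and over $k[Y]$, while $X$ and $Y$ are algebraic over $k(z)$.

These four polynomial relations specialize on a dense open subset of a finite cover of the base, and the specialized coefficients have height at most $CH$. We may assume that the last two relations remain irreducible, with the same degrees. Let $z(P)$ be the value of $z$ at a point of the normalized family above $P$. The two integrality relations give
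$$\log^+|z(P)|_v\leq C\log^+\min\{|x|_v,|y|_v\}+\log\rho_v$$
with $h(\rho)\leq CH$. The other two give $h(x)+h(y)\leq C(h(z(P))+H)$. Summing over $v$ proves the lemma on this open subset, and Noetherian induction completes the proof.
\end{proof}

\section{Points of small height}\label{small}

The following statement is a combination of known results.

\begin{theorem}\label{bogomolov}
There is a constant $\eps=\eps(d,\delta)>0$ such that, for every non-special triple over $\Qbar$, at most $C$ points $P\in Z(\Qbar)$ satisfy $\hh(P)\leq\eps H$.
\end{theorem}

\begin{proof}
We first prove this with $H_0=1+h(f)+h(g)$ in place of $H$.

Suppose that $f$ or $g$ is not exceptional. The curve $Z$ is not preperiodic and dominates both axes. Under these hypotheses, \cite[Theorem 1.5]{JY} states that the canonical height of $Z$ in $\P^1\times\P^1$ is at least $C^{-1}\max\{1,h_{\mathrm{mod}}(f)+h_{\mathrm{mod}}(g)\}$, where $h_{\mathrm{mod}}$ is a height on the moduli space of rational maps. The map from monic centered polynomials to the moduli space has finite fibers, so this lower bound is at least $H_0/C$.

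The map $\Phi$ extends to an endomorphism of $\P^2$ of height at most $H_0$, whose canonical height lies between $\hh/2$ and $\hh$. By Zhang's inequalities for the essential minimum, the canonical height of $Z$ in $\P^2$ is also at least $H_0/C$.

We now apply \cite[Theorem 1.1]{MY}, in the form given in \cite[Theorem 2.1]{JY}. It says that if $\Psi$ is an endomorphism of $\P^N$ of degree $d$, and $V$ is a curve with $\hh_\Psi(V)\geq c\max\{1,h(\Psi)\}$, then at most $M$ points of $V$ have canonical height less than $c'\,\hh_\Psi(V)$. Here $M$ and $c'>0$ depend only on $c$, $N$, $d$ and $\deg V$. This proves the claim in this case.

If $f$ and $g$ are both exceptional, then $H_0\leq C$. The curve $\pi^{-1}(Z)\subset\Gm^2$ has degree at most $C$ and contains no coset of positive dimension. By Bombieri and Zannier \cite{BZ}, it has at most $C$ points of height at most $1/C$. Since $\hh_f(\pi_f(u))\geq h(u)$, and likewise for $g$, the claim follows again.

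Finally, suppose that $\delta^2+1$ points of $Z$ satisfy $\hh(P)\leq\eps H$. Up to a scalar, $F$ is the only polynomial of degree at most $\deg Z$ that vanishes at them. Cramer's rule gives $h(F)\leq C(\eps H+H_0)$. For $\eps$ small this implies $H\leq CH_0$, and the theorem follows from the claim.
\end{proof}

\section{Gaps between returns}\label{gapsection}

\subsection{Proof of Theorem \ref{gap}}
Let $K$ be a field of definition for the triple and for $P=(x,y)$, and let $\rho$ be as in Lemma \ref{bottcher}. Fix a place $v$ with $\min\{|x|_v,|y|_v\}>\rho_v$. The same inequality holds at all later points of the orbit. Each of the $2\delta+1$ points $\Phi^{n_j}(P)$ therefore lies on an unbounded root of $F$ at $v$.

There are at most $\delta$ roots, so three of these points lie on the same root $Y=\alpha X^{p/q}+\cdots$. Call them $(x_i,y_i)$, for $i=1,2,3$, and let $n<n'<n''$ be their times. Put
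$$N=d^{n'-n},\qquad M=d^{n''-n},\qquad \eps_i=\eps_Y(x_i).$$
The quantity $\phi_g(y)^q/\phi_f(x)^p$ is raised to the power $d$ by each application of $\Phi$. So \eqref{deviation} gives
\begin{equation}\label{two}
1+\eps_2=\alpha^{q(N-1)}(1+\eps_1)^N,\qquad 1+\eps_3=\alpha^{q(M-1)}(1+\eps_1)^M.
\end{equation}

Suppose that $\eps_Y=0$. Then $\alpha^{qN}=\alpha^q$. Since $p$ and $q$ are coprime, the equation $\phi_g(y)^q=\alpha^q\phi_f(x)^p$ defines a single formal branch at $(\infty,\infty)$. This branch lies on $Z$ and is mapped to itself by $\Phi^{n'-n}$. Hence $Z$ is periodic, contrary to our hypothesis.

So $\eps_Y\neq0$. Put $\eta=1/(4e)$. We have $|x_2|_v,|x_3|_v\geq|x_1|_v^{3/2}$ and $|x_1|_v\geq|x|_v$, so Lemma \ref{bottcher}(3) gives
\begin{equation}\label{sizes}
0<|\eps_1|_v\leq|x|_v^{-\eta},\qquad \max\{|\eps_2|_v,|\eps_3|_v\}\leq|x|_v^{-\eta}|\eps_1|_v.
\end{equation}
Eliminating $\alpha$ from \eqref{two}, we obtain
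\begin{equation}\label{three}
(1+\eps_1)^{M-N}=(1+\eps_2)^{M-1}(1+\eps_3)^{1-N}.
\end{equation}

If $v$ is finite, expanding \eqref{three} gives
$$|M-N|_v\,|\eps_1|_v\leq\max\{|\eps_1|_v^2,|\eps_2|_v,|\eps_3|_v\}\leq|x|_v^{-\eta}|\eps_1|_v,$$
so that $|x|_v^\eta\leq|M-N|_v^{-1}$.

If $v$ is archimedean, we claim that $|x|_v^\eta\leq8M$. Otherwise each $|\eps_i|_v$ is less than $1/(8M)$, and \eqref{three} remains an equality after taking principal logarithms of the factors. This gives
$$\tfrac12|\eps_1|_v\leq4M\max\{|\eps_2|_v,|\eps_3|_v\},$$
and then \eqref{sizes} yields $|x|_v^\eta\leq8M$ after all.

The three times depend on $v$, but there are at most $C$ choices for them. Let $\Pi$ be the product of the integers $M-N$ over all choices, so that $\log\Pi\leq Cn_{2\delta}$. We have shown that $\log^+\min\{|x|_v,|y|_v\}$ is at most
$$\log\rho_v+C\log|\Pi|_v^{-1}\quad\mbox{for $v$ finite},\qquad \log\rho_v+Cn_{2\delta}\quad\mbox{for $v$ archimedean}.$$
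By the product formula for $\Pi$, it follows that $\sum_v r_vG_v(P)\leq C(H+n_{2\delta})$. Lemma \ref{mass} completes the proof. \qed

\subsection{Large points}\label{large}
Fix $A\geq1$ to be at least twice the constants $C$ of Theorem \ref{gap} and Lemma \ref{mass}. If $P\in Z$ is large, then $H\leq\hh(P)/A$, and these two results become
\begin{equation}\label{largegap}
\hh(P)\leq A\,n_{2\delta},\qquad \hh(P)\leq A\sum_v r_vG_v(P).
\end{equation}
The first inequality applies whenever $0=n_0<\cdots<n_{2\delta}$ are return times.

\begin{lemma}\label{fewsmall}
There is an integer $B_1=B_1(d,\delta)$ such that, for a non-special triple over $\Qbar$, an orbit in $\A^2(\Qbar)$ has at most $B_1$ points on $Z$ that are not large.
\end{lemma}

\begin{proof}
Theorem \ref{bogomolov} counts the points with $\hh\leq\eps H$. Since $\hh\circ\Phi=d\,\hh$, at most $1+\log_2(A/\eps)$ points of an orbit have $\eps H<\hh<AH$.
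\end{proof}

\subsection{Proof of Theorem \ref{degree}}
Take $J=B_1+2\delta$. Normalize $F$ so that its first nonzero coefficient is $1$. By Lemma \ref{special}, the non-special triples then form a constructible set $\cU$ defined over $\Q$, in an affine space of dimension at most $C$. Write $\cU$ as a finite union of locally closed sets defined over $\Q$, and let $\cU_0$ be one that contains the given triple.

Let $W\subset\overline{\cU_0}\times\A^2$ be the closed set of those $(f',g',F',P')$ for which
$$F'\big((f',g')^{n_j}(P')\big)=0,\qquad 0\leq j\leq J.$$
These equations have rational coefficients and degree at most $Cd^{n_J}$. Let $W_0\subset W$ be the open subset where the triple belongs to $\cU_0$ and the $J+1$ points $(f',g')^{n_j}(P')$ are distinct. The given data define a point of $W_0$, because a large point is not preperiodic.

We claim that $W_0(\Qbar)$ has bounded height. Take a point of it, and write $H'$ and $\hh'$ for the associated heights. By Lemma \ref{fewsmall}, there is an index $j\leq B_1$ for which $P'_j=(f',g')^{n_j}(P')$ is large. At least $2\delta$ of the listed returns come after it. So \eqref{largegap} gives
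$$AH'\leq\hh'(P'_j)\leq A\,n_J.$$
Thus $H'\leq n_J$ and $\hh'(P')\leq An_J$, which proves the claim.

On a variety of positive dimension some coordinate takes all but finitely many values, so the height is unbounded. Hence $W_0$ is finite, and the given point is isolated in $W$. Its Galois conjugates are isolated points of $W$ as well. By B\'ezout's theorem, there are at most $(Cd^{n_J})^C$ of them. \qed

\section{Approximation on curves}\label{roth}

This section involves no dynamics. The important feature of the next proposition is that $m$ is fixed in advance, independently of the field and of the curves.

\begin{prop}\label{approx}
Fix integers $m\geq2$ and $e\geq1$. There is a constant $c_0=c_0(m,e)$ with the following property.

Let $K'/K$ be an extension of number fields of degree $R$, let $w$ be a place of $K$ extended to $\Qbar$, and let $0<\theta\leq1$. For $1\leq j\leq m$, let $F_j\in K[X,Y]$ be absolutely irreducible, of degree $l_j$ in $Y$. Let $(x_j,y_j)\in K^2$ be a point at which $F_j=0$ and $\partial_YF_j\neq0$. Put
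$$\Omega=2+\frac1\theta+\sum_j\big(\deg F_j+h(F_j)\big),\qquad\Lambda=\Omega^{c_0}.$$
Assume that
\begin{enumerate}
\item[(a)] $h(x_1)\geq\Lambda$, and $h(x_{j+1})\geq\Lambda\,h(x_j)$ for $j<m$;
\item[(b)] $r_w\log|x_j|_w\geq\theta\,h(x_j)$ for all $j$;
\item[(c)] each $(x_j,y_j)$ lies at $w$ on a root of $F_j$ that belongs to $K'((X^{-1/e}))$.
\end{enumerate}
Then
$$l_1\cdots l_m<3R\left(\frac{2e(m+2)}{\theta}\right)^m.$$
\end{prop}

We will use Roth's lemma in the following form \cite[Lemma 6.3.7]{BG}. Let $N\in\Qbar[X_1,\ldots,X_m]$ be nonzero, of degree at most $d_j$ in $X_j$, and let $0<\sigma\leq1/2$. Suppose that
\begin{equation}\label{rothhyp}
d_{j+1}\leq\sigma d_j\quad\mbox{and}\quad \min_j d_j\,h(x_j)\geq\sigma^{-1}\big(h(N)+4md_1\big).
\end{equation}
Then $N(x+t)$ has a nonzero coefficient of some $t^\mu$ with $\sum_j\mu_j/d_j\leq2m\sigma^{1/2^{m-1}}$.

\begin{proof}[Proof of Proposition \ref{approx}]
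Put $l=l_1\cdots l_m$ and $\tau=2(m+2)/\theta$, and suppose that $l\geq3R(e\tau)^m$. In this proof, $c$ denotes constants that depend only on $m$ and $e$. The constant $c_0$ is chosen last.

By (a), the leading coefficient of $F_j$ in $Y$ does not vanish at $x_j$. Multiplying $Y$ by this coefficient, we may assume that $F_j$ is monic in $Y$, at the cost of replacing $\Omega$ by a bounded power. Let $\rho$ be an adelic radius of height at most $\Omega^c$ for which Lemma \ref{eisenstein} holds for all the $F_j$.

Write $h_j=h(x_j)$. Let $T$ be a parameter that tends to infinity while all other data stay fixed, and put $q_j=\lfloor T/h_j\rfloor$. Call a quantity \emph{negligible} if it is at most $\Omega^cT/\Lambda$ for all large $T$. By (a), the quantities $\Omega^cq_j$ are negligible. So is anything that is $o(T)$.

\medskip
{\bf Step 1: the auxiliary polynomial.}
We look for a nonzero polynomial $Q\in K[X_1,Y_1,\ldots,X_m,Y_m]$ of degree at most $q_j-\Omega^2$ in $X_j$ and less than $l_j$ in $Y_j$. It has $(1+o(1))\,l\,q_1\cdots q_m$ unknown coefficients. Substituting for each $Y_j$ the root given by (c), we get a series
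$$Q_\infty=\sum_\nu c_\nu\prod_jX_j^{q_j-\nu_j},\qquad \nu_j\in\tfrac1e\mathbb Z_{\geq0}.$$
We require that
\begin{equation}\label{vanish}
c_\nu=0\quad\mbox{whenever } \nu_j\leq\tau q_j\mbox{ for all } j.
\end{equation}
These are $(1+o(1))(e\tau)^mq_1\cdots q_m$ linear conditions with coefficients in $K'$. For large $T$, the number of unknowns is at least $2R$ times the number of conditions.

By Lemma \ref{eisenstein}, the coefficients of the linear form $c_\nu$ are bounded at $v$ by $\prod_j\rho_v^{\nu_j+\Omega^c}$. At the archimedean places there is a further factor, bounded by a fixed polynomial in $\nu$. Each condition in \eqref{vanish} therefore has negligible height. The relative Siegel lemma \cite[Theorem 2.9.19]{BG} gives a nonzero solution $Q$ over $K$ with $h(Q)$ negligible. The discriminant of $K$ enters only through a term independent of $T$.

\medskip
{\bf Step 2: a nonzero Taylor coefficient.}
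Let $y_j(t)\in K[[t]]$ be the solution of $F_j(x_j+t,y_j(t))=0$ with $y_j(0)=y_j$. Write
$$Q\big(x_1+t_1,y_1(t_1),\ldots,x_m+t_m,y_m(t_m)\big)=\sum_\mu\xi_\mu t^\mu,\qquad\xi_\mu\in K.$$
Let $\eta=\Omega^{-c_1}$, where $c_1=c_1(m,e)$ will be fixed in Step 3. We claim that
\begin{equation}\label{nonzero}
\xi_\mu\neq0\quad\mbox{for some $\mu$ with}\quad\sum_j\mu_j/q_j\leq\eta.
\end{equation}

The ring $K[X_1,Y_1,\ldots,X_m,Y_m]/(F_1,\ldots,F_m)$ is a domain, since the $F_j$ are absolutely irreducible. It is free of rank $l$ over $K[X_1,\ldots,X_m]$, and the image of $Q$ in it is nonzero. Let $N$ be the determinant of multiplication by $Q$. This is a nonzero polynomial in $X_1,\ldots,X_m$, and it is a multiple of $Q$ in the ring. So $\sum\xi_\mu t^\mu$ divides $N(x+t)$.

The entries of the matrix are obtained from $Q$ by a number of reductions modulo the $F_j$ that is independent of $T$. Hence $N$ has degree at most $d_j=2lq_j$ in $X_j$, and $h(N)\leq l\,h(Q)+o(T)$ is negligible.

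Apply Roth's lemma with $\sigma=(\eta/(4lm))^{2^{m-1}}$, so that $\sigma^{-1}\leq\Omega^c$. For large $T$ we have $d_{j+1}/d_j\leq2/\Lambda$ and $d_jh_j\geq T$, while $h(N)+4md_1$ is negligible. So \eqref{rothhyp} holds once $c_0$ is large. We obtain a nonzero coefficient of $t^\mu$ in $N(x+t)$ with $\sum\mu_j/q_j\leq\eta$, and \eqref{nonzero} follows. Fix such a coefficient $\xi=\xi_\mu$.

\medskip
{\bf Step 3: the product formula.}
Consider first the places $v\neq w$. Apply Lemma \ref{eisenstein} to $F_j(x_j+1/X,Y)$ with its denominator cleared. This polynomial has height at most $\Omega^ch_j$. We get an adelic radius $\rho_j$ of height at most $\Omega^ch_j$ such that the coefficient of $t^i$ in $y_j(t)$ is at most $\rho_{j,v}^{\,i+\Omega^c}$. Hence
$$\log|\xi|_v\leq\log\|Q\|_v+\sum_j\Big(q_j\log^+|x_j|_v+(\mu_j+\Omega^c)\log\rho_{j,v}\Big),$$
with a further negligible term at the archimedean places. Since $\sum_j\mu_jh_j\leq\eta T$, we find
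\begin{equation}\label{away}
\sum_{v\neq w}r_v\log|\xi|_v\leq\sum_{v\neq w}r_v\Big(\log\|Q\|_v+\sum_jq_j\log^+|x_j|_v\Big)+\Omega^c\eta T+\mbox{negligible}.
\end{equation}
The exponent $c$ in the term $\Omega^c\eta T$ does not depend on $c_1$. We fix $c_1$ so that this term is at most $T$.

Now consider $w$. By (a) and (b) we have $r_w\log|x_j|_w\geq\theta\Lambda$. Also $r_w\log\rho_w\leq\Omega^c$ and $r_w\leq1$. So $|x_j|_w^{1/2}\geq8e^2\rho_w$ once $c_0$ is large.

It follows that the chosen $e$-th root of $x_j$ extends analytically to the disk $|X_j-x_j|_w\leq1$, and that $Q_\infty$ converges on the product of these disks. By (c) and the implicit function theorem, $\sum\xi_\mu t^\mu$ is the Taylor series of $Q_\infty$ at $x$. The bounds of Step 1 give
$$|c_\nu|_w\leq\exp(o(T))\,\|Q\|_w\prod_j(2\rho_w)^{\nu_j},$$
uniformly in $\nu$. On the polydisk we have $2\rho_w/|X_j|_w\leq\frac12|x_j|_w^{-1/2}$. By \eqref{vanish}, every nonzero term of $Q_\infty$ has $\nu_j>\tau q_j$ for some $j$. Cauchy's inequality now gives
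$$|\xi|_w\leq\exp(o(T))\,\|Q\|_w\,\prod_j(2|x_j|_w)^{q_j}\cdot\max_j|x_j|_w^{-\tau q_j/2}.$$
By (b) we have $q_jr_w\log|x_j|_w\geq\theta T-o(T)$, and $\tau\theta/2=m+2$. Therefore
\begin{equation}\label{at}
r_w\log|\xi|_w\leq r_w\Big(\log\|Q\|_w+\sum_jq_j\log|x_j|_w\Big)-(m+2)T+\mbox{negligible}.
\end{equation}

Add \eqref{away} and \eqref{at}, and use $q_jh_j\leq T$. The product formula for $\xi\neq0$ gives
$$0\leq h(Q)+mT+T-(m+2)T+\mbox{negligible}\leq-T+\Omega^cT/\Lambda.$$
This is false when $c_0$ is large enough.
\end{proof}

\section{Proof of Theorem \ref{late}}\label{latesection}

Put $\Theta=D+\hh(P)$. Then $\Theta\geq2$ and $H\leq\Theta$. Let $K$ be the given field of definition, enlarged so that it contains the coefficients of the roots of $F$. The Galois group permutes these roots, so $[K:\Q]\leq CD$. Write $\Phi^n(P)=(a_n,b_n)$.

\subsection{The choice of a place}
We have $G_v(P)=0$ unless $v$ is archimedean or $\max\{|a_0|_v,\|f\|_v\}>1$. Each finite place of the second kind contributes at least $(\log2)/[K:\Q]$ to $h(a_0)+h(f)$. So there are at most $\Theta^C$ places with $G_v(P)>0$. By \eqref{largegap}, one of them, say $w$, satisfies
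$$r_wG_w(P)\geq\Theta^{-C}\hh(P).$$
Extend $w$ to $\Qbar$.

Recall that $G_w(\Phi^n(P))=d^nG_w(P)$, and that $r_wG_w$ differs from $r_w\log^+\min\{|x|_w,|y|_w\}$ by at most $CH$. Put $H_n=2d^n\hh(P)$. Then there is $\theta=\Theta^{-C}$ such that
\begin{equation}\label{escape}
r_w\log\min\{|a_n|_w,|b_n|_w\}\geq\theta H_n\quad\mbox{and}\quad h(a_n)\leq H_n\qquad\mbox{for all } n\geq\Theta^C.
\end{equation}
In particular, $h(a_n)$ and $h(b_n)$ are at least $\theta H_n$ for these $n$.

Let $\omega$ be the number of primes dividing $d$, and recall that $e=\delta!$. We set
$$m=\delta(\omega+1)+1,\qquad\Delta=3d^m\left(\frac{2e(m+2)}{\theta}\right)^m.$$
Note that $\delta\leq\Delta\leq\Theta^C$.

\subsection{Preimages of the curve}
Let $t\geq\Theta^C$ be a return time, and let $0\leq s\leq t/2$. The point $(a_{t-s},b_{t-s})$ is a zero of $F(f^s(X),g^s(Y))$. The derivative of this polynomial in $Y$ at that point is
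$$\partial_YF(a_t,b_t)\prod_{i=1}^sg'(b_{t-i}).$$
The zeros of $\partial_YF$ on $Z$ and the zeros of $g'$ have height at most $CH$. So this derivative is nonzero, by \eqref{escape}.

The point therefore lies on exactly one irreducible component $Z_s$ of $\Phi^{-s}(Z)$. By uniqueness, $Z_s$ is defined over $K$ and $\Phi(Z_{s+1})=Z_s$. Let $F_s\in K[X,Y]$ be its irreducible equation, and let $l_s$ be the degree of $F_s$ in $Y$. Then $\partial_YF_s$ does not vanish at $(a_{t-s},b_{t-s})$.

\begin{lemma}\label{grow}
There is an integer $S\leq\exp(\Theta^C)$ such that, for every return time $t\geq2S$, some $s\leq S$ satisfies
$$\Delta<l_s\leq d\Delta\quad\mbox{and}\quad\deg F_s+h(F_s)\leq\Theta^C.$$
\end{lemma}

\begin{proof}
Since $F_{s+1}$ divides $F_s(f(X),g(Y))$, we have $l_{s+1}\leq d\,l_s$. Since $f$ and $g$ have the same degree, the two coordinate functions have degrees in the same ratio on $Z_s$ as on $Z$. So $k=\deg F_s$ is at most $(\delta+1)l_s$.

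Choose $k^2+1$ points $(x,y)$ on $Z_s$ whose first coordinates are distinct integers between $0$ and $k^2+k$. Applying \eqref{xy} to $\Phi^s(x,y)\in Z$ gives
$$d^s\hh_g(y)\leq C\big(d^s\hh_f(x)+H\big),$$
so these points have height at most $CkH$. They determine $F_s$ up to a scalar among polynomials of degree at most $k$. Cramer's rule gives $h(F_s)\leq(2kH)^C$, a bound that does not involve $s$.

In particular, $\deg F_s+h(F_s)\leq\Theta^C$ whenever $l_s\leq d\Delta$. By counting minimal polynomials, $K$ has at most $\exp(\Theta^C)$ elements of height at most $\Theta^C$. So there are at most $\exp(\Theta^C)$ curves over $K$ whose equations satisfy this bound. Take $S$ larger than this number, and large enough that $Z_s$ is defined for $s\leq S$ and $t\geq2S$.

If $l_s\leq\Delta$ for all $s\leq S$, then $Z_s=Z_{s'}$ for some $s<s'\leq S$. This curve is periodic, and so is its image $Z$, a contradiction. The least $s$ with $l_s>\Delta$ has the required properties.
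\end{proof}

\subsection{Fields of definition of the branches}
Suppose that $t_1,\ldots,t_m$ are return times with $t_1\geq E$ and $t_{j+1}-t_j\geq E$, where $E\geq2S$. For each $t_j$, choose $s_j$ by Lemma \ref{grow}. From now on, write $F_j$ and $l_j$ for the corresponding polynomial and its degree in $Y$, and put $(x_j,y_j)=(a_{t_j-s_j},b_{t_j-s_j})$.

We apply Proposition \ref{approx} to these data. Here $\Omega$ and $\Lambda$ are at most $\Theta^C$. Condition (b) is contained in \eqref{escape}, which also gives
$$h(x_1)\geq\theta\,d^{E-S},\qquad h(x_{j+1})/h(x_j)\geq\theta\,d^{E-S}.$$
So (a) holds if the constant in the definition of $E$ is large enough.

By Lemma \ref{eisenstein} and \eqref{escape}, the point $(x_j,y_j)$ lies on a root $Y_j$ of $F_j$ at $w$. This root is unbounded, because otherwise $r_w\log|y_j|_w\leq\Theta^C$. It solves an equation
$$g^{s_j}(Y_j)=Y\big(f^{s_j}(X)\big),$$
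where $Y=\alpha_jX^{p/q}+\cdots$ is an unbounded root of $F$. The right-hand side belongs to $K((X^{-1/e}))$. Since $f$ and $g$ are monic, Hensel's lemma shows that
$$Y_j=\beta_jX^{p/q}+\cdots\in K(\beta_j)((X^{-1/e})),\qquad\beta_j^{\,d^{s_j}}=\alpha_j.$$
Distinct conjugates of $\beta_j$ over $K$ give distinct roots of $F_j$. Hence
$$[K(\beta_j):K]\leq l_j\leq d\Delta.$$

Let $K'=K(\beta_1,\ldots,\beta_m)$, so that (c) holds. We claim that $m-1$ of the $\beta_j$ suffice to generate $K'$.

The $\alpha_j$ take at most $\delta$ values. Consider the indices $j$ belonging to one value, and let $i$ be one of them for which $s_i$ is maximal. The quotients
$$\zeta_j=\beta_j\big/\beta_i^{\,d^{s_i-s_j}}$$
are roots of unity whose orders divide a power of $d$. The cyclic group they generate is generated by at most $\omega$ of them: for each prime dividing $d$, take one whose order is divisible by the highest power of that prime. So the $\beta_j$ with this value of $\alpha_j$ lie in the field generated by at most $\omega+1$ of them. Since $\delta(\omega+1)=m-1$, the claim follows.

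Thus $R=[K':K]\leq(d\Delta)^{m-1}$. By the choice of $\Delta$,
$$l_1\cdots l_m>\Delta^m\geq R\,\Delta\,d^{1-m}\geq3R\left(\frac{2e(m+2)}{\theta}\right)^m.$$
This contradicts Proposition \ref{approx}, and Theorem \ref{late} is proved. \qed

\section{Proof of Theorem \ref{curves}}\label{curveproof}

By Lemma \ref{special}, we may assume that the triple is not special.

\subsection{Proof over $\Qbar$}
By Lemma \ref{fewsmall}, it suffices to bound the number of return times $0=n_0<n_1<\cdots$ of a large point $P\in Z(\Qbar)$. Suppose that there are more of them than any bound named below.

Each point $\Phi^{n_j}(P)$ is large, with height $d^{n_j}\hh(P)\geq2^{n_j}A$. Applying \eqref{largegap} to it gives
\begin{equation}\label{tower}
n_{j+2\delta}-n_j\geq2^{n_j}.
\end{equation}
We also have $\hh(P)\leq An_J$ by \eqref{largegap}, and we may take $D\leq\exp(Cn_J)$ by Theorem \ref{degree}. So the number $E$ of Theorem \ref{late} satisfies
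$$E\leq\exp\big(\exp(Cn_J)\big).$$

By \eqref{tower}, there is an index $j_1$, depending only on $d$ and $\delta$, such that $n_{j_1}\geq E$. Put $t_i=n_{j_1+2\delta(i-1)}$ for $1\leq i\leq m$. Then $t_1\geq E$, and \eqref{tower} gives $t_{i+1}-t_i\geq2^{t_i}\geq E$. This contradicts Theorem \ref{late}. So $P$ has at most $j_1+2\delta m$ return times.

\subsection{Proof over $\C$}\label{overC}
Fix distinct integers $n_0,\ldots,n_B\geq0$. Consider the non-special triples and points $P$ for which the $\Phi^{n_j}(P)$ are distinct points of $Z$. By Lemma \ref{special}, they form a constructible set defined over $\Q$. If this set has a complex point, then it has an algebraic point. So the bound over $\Qbar$ also holds over $\C$. \qed

\section{Proof of Theorem \ref{orbits}}\label{orbitproof}

We prove Theorem \ref{orbits} and Corollary \ref{rank} together, with $\delta=1$. When $f$ and $g$ are made monic and centered, the diagonal becomes a line
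$$L=\{y=\alpha x+\gamma\},\qquad\alpha\neq0.$$
The original polynomials have no common iterate, which means exactly that $L$ is not periodic. Let $\cA$ be an orbit of $f$ and $\cB$ an orbit of $g$. For the corollary, we also allow $\cA=\Preper(f)$ and $\cB=\Preper(g)$. We must bound the size of
$$\cX=L\cap(\cA\times\cB).$$

\begin{lemma}\label{sync}
Let $u\colon\cA\to[0,\infty)$ and $u'\colon\cB\to[0,\infty)$ satisfy $u\circ f=d\,u$ and $u'\circ g=d\,u'$. Let $C_0,\eps,\eta>0$. The number of points $(x,y)\in\cX$ with
$$|u(x)-u'(y)|\leq C_0\eta\quad\mbox{and}\quad u(x)+u'(y)\geq\eps\eta$$
is bounded in terms of $d$, $C_0$ and $\eps$.
\end{lemma}

\begin{proof}
The functions $u$ and $u'$ vanish at preperiodic points. Along an orbit, their positive values form a geometric progression of ratio $d$.

If $u(x)\leq4C_0\eta$, then $u(x)$ or $u'(y)$ lies between $\eps\eta/2$ and $5C_0\eta$. This allows only a bounded number of points.

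If $u(x)>4C_0\eta$, then $\cA$ and $\cB$ are infinite orbits, say of $a$ and $b$. Writing $x=f^n(a)$ and $y=g^k(b)$, we have
$$\frac34<\frac{u'(y)}{u(x)}=d^{k-n}\,\frac{u'(b)}{u(a)}<\frac54.$$
This determines $k-n$. So all these points lie in a single orbit of $\Phi$, and Theorem \ref{curves} applies.
\end{proof}

\subsection{Non-special lines}
A finite subset of $\cX$ is described by finitely many equations and inequations over $\Q$. As in \S\ref{overC}, we may therefore assume that all data are algebraic. On $L$ we have $|\hh_f(x)-\hh_g(y)|\leq CH$. By Theorem \ref{bogomolov}, all but $C$ points of $L(\Qbar)$ satisfy $\hh_f(x)+\hh_g(y)\geq\eps H$. Now apply Lemma \ref{sync} with $u=\hh_f$, $u'=\hh_g$ and $\eta=H$.

\subsection{Special lines}
Here we work over $\C$. We first show that
\begin{equation}\label{aligned}
\phi_g(\alpha z+\gamma)=\alpha\,\phi_f(z).
\end{equation}
If $L$ is preperiodic, then $z\mapsto\alpha z+\gamma$ carries $\Preper(f)$ onto $\Preper(g)$. It therefore identifies the Julia sets and their Green's functions. The quotient of the two sides of \eqref{aligned} then has constant modulus near $\infty$, and it tends to $1$, so it equals $1$. If instead $L$ is the image of a coset, then \eqref{aligned} holds because $\phi_f$ and $\phi_g$ are the inverses of $\pi_f$ and $\pi_g$ near $\infty$, and the branch of $L$ at infinity lifts to a coset on which the two coordinates are proportional.

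Comparing constant terms in \eqref{aligned} gives $\gamma=0$. Since $f$ is the polynomial part of $\phi_f^d$, and likewise for $g$, we get $g(\alpha z)=\alpha^df(z)$. The functional equations then show that \eqref{aligned} also holds with $\alpha^d$ in place of $\alpha$. By induction,
\begin{equation}\label{iterates}
g^n(\alpha z)=\alpha^{d^n}f^n(z)\quad\mbox{for all } n\geq0.
\end{equation}
As $L$ is not periodic, $\alpha^{d^n}\neq\alpha$ for all $n\geq1$.

Put $\lambda=\alpha^{d-1}$. Comparing \eqref{aligned} for $\alpha$ and for $\alpha^d$ gives $\phi_f(\lambda z)=\lambda\phi_f(z)$, and hence $f(\lambda z)=\lambda^df(z)$. So either $f=g=z^d$, or $\alpha$ is a root of unity of order at most $d^2$.

\medskip
{\bf Case 1.} Suppose that $\alpha$ is not a root of unity, so that $f=g=z^d$. Choose a homomorphism $\nu\colon\C^*\to\Q$ with $\nu(\alpha)=1$, and set $\nu(0)=0$. Away from the origin, $\nu(y)-\nu(x)=1$ on $L$. So Lemma \ref{sync} applies with $u=u'=|\nu|$ and $C_0=\eps=\eta=1$.

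If $\alpha$ is a root of unity, then \eqref{iterates} shows that the original polynomials have the same preperiodic points. This completes the proof of Corollary \ref{rank}. In the remaining cases $\cA$ and $\cB$ are orbits, and we identify a point of $\cX$ with its first coordinate.

\medskip
{\bf Case 2.} Suppose that $\alpha$ is a root of unity and $\cA$ is infinite. Let $x$ and $x'=f^n(x)$ belong to $\cX$, with $n\geq1$. The map $f$ acts on the orbits of the finite group $\langle\lambda\rangle$. So the points $f^i(x)$ lie in distinct $\langle\lambda\rangle$-orbits, since otherwise $x$ would be preperiodic.

One of $\alpha x$ and $\alpha x'$ is an iterate of the other under $g$. By \eqref{iterates}, the only possibility is $\alpha x'=g^n(\alpha x)=\alpha^{d^n}x'$. This forces $x'=0$. Thus $|\cX|\leq2$.

\medskip
{\bf Case 3.} Suppose that $\alpha$ is a root of unity and $\cA$ is finite. Let $T\geq1$ be the preperiod of $\alpha$ under $z\mapsto z^d$. For $x\in\cX$, let $\tau(x)$ be the preperiod of $x$ under $f$, and let $\tau'(x)$ be that of $\alpha x$ under $g$. The sequence $\alpha^{d^n}$ is purely periodic for $n\geq T$, so \eqref{iterates} gives
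$$\max\{\tau(x),T\}=\max\{\tau'(x),T\}.$$

In an orbit, each positive preperiod occurs at most once. If $\tau(x)>\tau(x')>T$, put $n=\tau(x)-\tau(x')$. Then $x'=f^n(x)$ and $\alpha x'=g^n(\alpha x)$, so that $x'=0$ as in Case 2. Hence at most two points have $\tau>T$. At most two more have $\tau=T$ or $\tau'=T$.

For the remaining points, both $f^n(x)$ and $\alpha^{d^n}f^n(x)$ are purely periodic for $n\geq T-1$. Since $\alpha^{d^{T-1}}$ is not periodic, this forces $f^{T-1}(x)=0$. If $f=z^d$, then $x=0$. Otherwise $T\leq d^2$, and there are at most $d^{d^2}$ such points.

This completes the proof of Theorem \ref{orbits}. \qed

\end{document}
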